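\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fuk}{\mathcal{W}}

\begin{document}

\title[Recognition problem for the standard contact sphere]{The recognition problem for the standard contact sphere and for standard symplectic $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \ge 4$ we prove that the standard contact structure on $S^{2n-1}$ cannot be recognized algorithmically, even among Stein fillable contact structures on $S^{2n-1}$. The same is true of the standard symplectic structure on $\R^{2n}$. Flexibility of Weinstein domains and vanishing of symplectic cohomology are also undecidable in these dimensions.
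\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two decision problems in symplectic topology: to recognize the standard contact structure on $S^{2n-1}$, and to recognize the standard symplectic structure on $\R^{2n}$.

So that the input is finite we work with {\it polynomial forms}, meaning 1-forms on $\R^{2n}$ whose coefficients are polynomials over $\mathbb{Q}$. Tarski's algorithm decides whether such a form is a contact form on the unit sphere, and whether it is a Liouville form on the unit ball $B^{2n}$. Both conditions are open, so up to deformation nothing is lost by considering only polynomial forms. The underlying manifold is fixed. Thus Novikov's theorem that $S^m$ is unrecognizable for $m \ge 5$ [VKF] does not settle either problem.

By work of Gromov and Eliashberg there is only one fillable contact structure on $S^3$, and only one Liouville structure on $B^4$ up to homotopy; see [CE, Chapter 16]. In higher dimensions there are exotic examples; see for instance [SS]. Seidel showed that in high dimensions the isomorphism problems for Liouville domains and for contact manifolds are unsolvable within a fixed diffeomorphism type [S, Section 6]. McLean proved this for Stein manifolds diffeomorphic to $\R^{2n}$ and for contact structures on $S^{2n-1}$, when $n \ge 8$ [Mc]. These proofs read off a group from the size of symplectic cohomology, and the structure shown to be unrecognizable is a specially constructed one whose symplectic cohomology is non-zero. As far as we know, the recognition problem for the standard structures has remained open in every dimension $2n \ge 6$. We prove the following.

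\begin{theorem}
\label{thm: sphere}
Let $n \ge 4$. No algorithm decides whether a polynomial contact form on $S^{2n-1}$ defines a contact structure that is contactomorphic to the standard one. This remains true if the structure is known to be Stein fillable.
\end{theorem}

\begin{theorem}
\label{thm: ball}
Let $n \ge 4$. Each of the following properties of a polynomial Liouville form on $B^{2n}$ is undecidable, even for forms known to be homotopic to Weinstein structures.

(1) Its completion is symplectomorphic to standard $\R^{2n}$.

(2) It embeds symplectically in standard $\R^{2n}$.

(3) It is homotopic to a flexible Weinstein structure.

(4) Its symplectic cohomology vanishes.
\end{theorem}

Theorem \ref{thm: ball}(1) extends from the ball to all Liouville domains with vanishing symplectic cohomology; see Theorem \ref{thm: general}. Both theorems are consequences of

\begin{theorem}
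\label{thm: main}
Let $n \ge 4$ and let $\Gamma$ be a finitely presented group. There is an algorithm that assigns to each word $w$ in the generators of $\Gamma$ a polynomial Liouville form $\lambda_w$ on $B^{2n}$, homotopic to a Weinstein structure, with the following properties.

(1) If $w \overset{\Gamma}{=} 1$ then $\lambda_w$ is homotopic to the standard form.

(2) If $w \overset{\Gamma}{\neq} 1$ then $SH(B^{2n},\lambda_w) \neq 0$.
\end{theorem}

Our model is Gordon's proof [G] that $\#_7(S^2 \times S^2)$ is PL unrecognizable, which refines Markov's argument [M]. (See [KLR] and [FHK] for related and later bounds.) The key step there is that a trivial word can be deleted from a relator by Andrews--Curtis moves, and that these moves do not change the manifold built from the presentation [G, Lemma 2.5 and Theorem 2.1]. So the triviality of $w$ identifies the manifold, and not merely its fundamental group.

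We apply this idea to an $n$-manifold $L_w$ whose boundary is a fixed Legendrian link $\Lambda$, and we glue $T^*L_w$ to a subcritical domain along $\Lambda$. If $w = 1$, the moves turn one relator into a certain loop $\mu \subset \Lambda$. Surgery on $\mu$ makes $\Lambda$ loose, and the h-principle for flexible Weinstein structures applies. If $w \neq 1$, a sheaf with microsupport in $\Lambda$ extends over $L_w$ and shows that symplectic cohomology is non-zero.

Several other ingredients have precedents. Cone singularities of fronts are used extensively in [CM]. The surgery on $\mu$ is a Legendrian ambient surgery in the sense of [DR]. Domains that become flexible after handles are attached were introduced in [MS]. The way our domains force an operator to be invertible is similar to the localizations of [LS].

Our method needs $n$-manifolds with arbitrary fundamental groups, and so it leaves one dimension open.

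\begin{question}
Can the standard contact structure on $S^5$ be recognized?
\end{question}

All the contact structures we construct are fillable, so we also do not answer the following.

\begin{question}
Is overtwistedness decidable for contact structures on $S^{2n-1}$, $n \ge 3$?
\end{question}

From now on $n \ge 4$ is fixed. Liouville or Weinstein structures are called {\it homotopic} if they are so after a diffeomorphism.

Symplectic cohomology $SH$, wrapped Fukaya categories $\Fuk$, and sheaves all have coefficients in $\F_2$.

We write $[x,y]$ for $x^{-1}y^{-1}xy$.

\section{A Legendrian link and its caps}

Recall that a Weinstein domain or cobordism of dimension $2n$ is {\it subcritical} if its handles have index less than $n$, and {\it flexible} if its $n$-handles are attached along loose Legendrian links [Mu],[CE]. We use Murphy's loose charts in the following form. Suppose that in some box the front of a Legendrian is the product of an $(n-2)$-disk with a plane arc that has one cusp and one transverse crossing. Then the Legendrian has a loose chart over that box. Indeed the arc is a stabilization, and the size condition holds because the cotangent fibers of the disk are unbounded.

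We need the following known results.

\begin{theorem}[{[CE, Theorem 13.1 and Corollary 14.2]}]
\label{thm: CE}
(1) Let $E$ be a $2n$-dimensional cobordism built from handles of index at most $n$, with an almost complex structure that is compatible with a given contact structure on $\partial_- E$. Then $E$ has a flexible Weinstein structure with these handles that induces the given contact structure.

(2) A flexible Weinstein cobordism of dimension $2n$ that is diffeomorphic to a product is homotopic to one without critical points. In particular, a flexible Weinstein domain diffeomorphic to $B^{2n}$ is homotopic to the standard ball.
\end{theorem}

\begin{theorem}
\label{thm: SH}
Let $W$ be a Liouville domain. Its symplectic cohomology depends only on its homotopy class, and is zero for the standard ball.

(1) {\rm [V],[R]} If $SH(W) = 0$ and the Liouville domain $W_0$ has an exact codimension 0 embedding in $W$, then $SH(W_0) = 0$.

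(2) {\rm [R]} If $SH(W) = 0$ then every object of $\Fuk(W)$ is zero.

(3) {\rm [S, Corollary 6.5]} If $\partial W$ is contactomorphic to the standard sphere then $SH(W) = 0$.
\end{theorem}

Let $N = S^{n-1} \times [-R,R]$, with $R$ large, and denote the last coordinate by $Z$. Let $V$ be the disk cotangent bundle of $N$ with its corners rounded. This is a subcritical Weinstein domain, homotopy equivalent to $S^{n-1}$. The part of $S^*N \subset \partial V$ on which the covector is positive on $\partial_Z$ is a region in $J^1(S^{n-1})$, so we can describe Legendrians in $\partial V$ by their fronts in $N$.

Choose a chart $\R^{n-2} \times \R \subset S^{n-1}$. Let $D$ be the ball of radius 40 in this chart, and let $\Sigma \subset D$ be the $(n-3)$-sphere of radius 20 in $\R^{n-2} \times \{0\}$. Near $\Sigma$ we have the tubular coordinates $(X,y) \in \R^2 \times \Sigma$. Let $f$ be a continuous function on $D$, smooth and positive on $\operatorname{int} D \setminus \Sigma$, such that
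$$f = |X| + \tfrac13 |X|^3 \quad \text{for } |X| \le 10,$$
and such that near $\partial D$, $f$ is the $3/2$ power of the distance to $\partial D$. Let $\Lambda_0$ be the Legendrian with front $Z = \pm f$. The front has a cusp edge over $\partial D$ and a cone singularity over each point of $\Sigma$. The Legendrian is smooth there: if the contact form is $dZ - P\,dX - q\,dy$, then over $|X| \le 10$ it is given by
\begin{equation}
\label{eq: cone}
X = se, \quad P = (1+s^2)e, \quad Z = s + \tfrac13 s^3, \quad q = 0,
\end{equation}
where $e \in S^1$, $|s| \le 10$ and $y \in \Sigma$.

Thus $\Lambda_0$ is the double of the exterior of $\Sigma$ in $D$, up to a rotation of the meridians. This exterior is a punctured $S^1 \times D^{n-2}$, so $\Lambda_0 \cong \#_2(S^1 \times S^{n-2})$. Its fundamental group is free on two generators $\mu$ and $\nu$, where $\mu$ is the circle $\{s = 0,\ y = y_0\}$. The Maslov class of $\Lambda_0$ is zero, because giving the lower sheet the value 0 and the upper sheet the value 1 defines a Maslov potential.

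Fix $c > \max f$, and for $i = 1,2,3$ let $\Lambda_i$ be the Legendrian sphere with front $Z = c+i$. Put
$$\Lambda = \Lambda_0 \cup \Lambda_1 \cup \Lambda_2 \cup \Lambda_3.$$

A {\it cap} is a compact, connected $n$-manifold $L$ together with an identification $\partial L = \Lambda$. Given a cap, let $W(L)$ be the Weinstein domain obtained by gluing the disk cotangent bundle of $L$ to $V$ along $\Lambda$; see [EGL]. It is homotopy equivalent to $V \cup_\Lambda L$. A handle decomposition of $L$ relative to $\partial L$ gives a Weinstein handle decomposition of $W(L)$ relative to $V$, with the same cores.

The next lemma realizes an ambient surgery on $\mu$ by a pair of Weinstein handles. Descriptions of this kind are known (compare [CET] in dimension 4), but we give a proof because we have to identify the result.

\begin{lemma}
\label{lem: surgery}
There is a Weinstein structure on $E = [0,1] \times \partial V$, agreeing near $\partial E$ with a piece of the symplectization, that has exactly two critical points $c_2$ and $c_3$, of indices 2 and 3. There is a Lagrangian cobordism $C \subset E$, tangent to the Liouville field, such that

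(1) the negative end of $C$ is Legendrian isotopic to $\Lambda$;

(2) $C$ contains $c_2$ but not $c_3$, and is obtained from $\Lambda \times I$ by attaching a 2-handle along $\mu$;

(3) the positive end $\Lambda_+$ of $C$ has a loose chart.
\end{lemma}

\begin{proof}
{\it Step 1: coordinates.} Take $y$ in a chart $\R^{n-3}$ centered at $y_0$, and substitute
$$x = P, \qquad p = -X, \qquad z = Z - X \cdot P.$$
The contact form becomes $dz - p\,dx - q\,dy$. By (\ref{eq: cone}), $\Lambda_0$ now has the front $z = \pm S_-$ over the domain $A_- = \{|x| \ge 1\}$, where $S_- = \frac23(|x|-1)^{3/2}$. The circle $\mu$ lies over $\{|x| = 1,\ y = 0\}$. All our changes take place in the region $|x|,|y| \le 3$, $|p|,|z| < 10$, which meets no other part of $\Lambda$.

If $G \ge 0$ is a defining function for a domain in $\R^{n-1}$ and $S = G^{3/2}$, let $\Lambda(S)$ be the Legendrian with front $z = \pm S$. For a fixed domain, such functions $S$ are closed under convex combinations, with constant or variable weights. So interpolating between them gives Legendrian isotopies.

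{\it Step 2: a vector field on the base.} Let $Q = \R^{n-1} \times [0,1]$, with coordinates $(x,y,t)$, and let $U = \{|x| < 2,\ |y| < 2\}$. We regard $Q$ as built from a cancelling pair of handles. The first is a 2-handle attached along $\{|x| = 1,\ y = 0\} \subset \partial A_-$, so that one half of it is attached to $A_-$. The second is a 3-handle, attached along the union of the disk $\{|x| \le 1,\ y = 0\}$ and a parallel copy of the core in the other half.

The first half of the 2-handle, together with a product on $A_-$, forms a domain $A \subset Q$. It is a cobordism from $A_-$ to a domain $A_+$, which is the union of $A_-$ and a neighborhood of the disk. We may take $A_+$ to contain the slab $|y| \le 1$. The handles give a gradient-like vector field $v_0$ on $Q$, tangent to the lateral boundary of $A$ and equal to $\partial_t$ outside a compact subset of $U \times (0,1)$. It has two zeros, $c_2 \in \partial A$ and $c_3 \notin A$, of indices 2 and 3. Near $c_2$ there are coordinates $(x',y',u)$ in which $A = \{u \ge 0\}$ and $v_0 = -x'\partial_{x'} + y'\partial_{y'} + u\partial_u$.

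Choose a metric on $Q$ that is Euclidean in these coordinates and standard outside a compact set. Let $\beta$ be a cutoff function of the distance $r$ to $c_2$, supported in the chart and equal to 1 near $c_2$, with $|r\beta'(r)| \le 1/10$. For small $\kappa > 0$ put
$$v = \kappa v_0 + (\tfrac23 - \kappa)\,\beta\, u\,\partial_u .$$
Then $v$ is gradient-like, has the same zeros as $v_0$, and is tangent to the lateral boundary of $A$. Both $\|\nabla v\|$ and $\|\nabla(\kappa\partial_t)\|$ are less than 1, and $v(u) = \frac23 u$ near $c_2$.

There is a defining function $G$ for $A$ with $v(G) = \frac23 G$. To construct it, set $G = u$ near $c_2$ and carry this back to $t = 0$ along the flow, using the equation. Extend the result from a neighborhood of the attaching circle to a defining function for $A_-$, and then flow forward. This defines $G$ everywhere, since each backward trajectory in $A$ reaches $t = 0$ or converges to $c_2$. For $\delta > 0$ the function $S = \delta G^{3/2}$ satisfies $v(S) = S$.

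{\it Step 3: the Weinstein structure.} On $T^*Q$ denote covectors by $\xi$, and put $\tau = \xi(\partial_t)$ and $\rho = |\xi|^2$. The form $\lambda_0 = \lambda_{\rm can} - \kappa\,d\tau$ makes $T^*Q$ a piece of the symplectization of $J^1(\R^{n-1})$, with $z = \kappa\tau$ on $t = 0$. (This requires reversing the signs of $z,p,q$, which preserves each $\Lambda(S)$.) Let $\chi$ be a cutoff function with small support, equal to 1 near 0, and put
$$\lambda = \lambda_0 - d\big(\chi(\rho)\,\xi(v - \kappa\partial_t)\big).$$
Since $\lambda - \lambda_0$ is compactly supported near the zero section over $U \times (0,1)$, $\lambda$ extends by the symplectization form to $E$.

The Liouville field of $\lambda_{\rm can} - d(\xi(v))$ is the sum of the radial field and the cotangent lift of $v$. It increases $\rho$ exponentially, because $\|\nabla v\| < 1$. The same holds for $\lambda_0$. The Hamiltonian flow of $\chi(\rho)$ preserves $\rho$, so the derivative of $\rho$ along the Liouville field of $\lambda$ is a convex combination of these two derivatives. On the zero section that field equals $v$. Hence its only zeros are $c_2$ and $c_3$, and they are hyperbolic, of indices 2 and 3. In each time direction every trajectory converges to a zero or reaches $\partial E$, and there are no cycles of trajectories. So the field is gradient-like, and $E$ is a Weinstein cobordism.

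Choose $\delta$ so small that the graphs of $\pm dS$ over $\bar U \times [0,1]$ lie where $\chi = 1$. Their union is a smooth Lagrangian, and it is embedded because $dS \neq 0$ in the interior of $A$. On it $\lambda = \pm(dS - d(v(S))) = 0$, so it is tangent to the Liouville field. By interpolating in $\{|x|,|y| < 3\} \setminus U$, we can isotope $\Lambda$ so that it agrees with $\Lambda(S|_{t=0})$ over $\bar U$; for small $\delta$ this keeps $|p|,|z| < 10$. Extending our Lagrangian cylindrically outside $U$ gives $C$. Over $U$ it is the double of $A$ along its lateral boundary, so (1) and (2) hold.

{\it Step 4: the loose chart.} In our region the positive end is $\Lambda(S_+)$, where $S_+$ is a function on $A_+$ that equals $S_-$ for $|x| \ge 3$. Choose a smooth, positive, radial function $S_1(x)$ on $\R^2$ with positive definite Hessian, equal to $S_-$ for $|x| \ge 3$. By an interpolation whose weights depend only on $y$, we may assume that $S_+ = S_1$ for $|y| \le 1/2$.

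Now return to the original coordinates. Over $\{|y| \le 1/2,\ |X| \le 10\}$ the front of $\Lambda_+$ is $Z = \pm S_1^*(|X|)$, where $S_1^*$ is the Legendre transform of $S_1$. This function is negative at 0, has positive derivative for $|X| > 0$, and equals $f$ for $|X| \ge \sqrt2$. So along a ray from a point near $(0,y_0)$ to $\partial D$, the two sheets cross once, transversally, and then meet in a cusp. Straighten the crossing locus and $\partial D$ by a diffeomorphism of the base, and rescale $Z$ by a positive function. Near the ray the front is then the product of this arc with a disk, which proves (3).
\end{proof}

\begin{proposition}
\label{prop: flexible}
Suppose that a cap $L$ has the form $C \cup_{\Lambda_+} L'$, with $L'$ connected. Then a Weinstein 3-handle can be attached to $W(L)$ so that the result is homotopic to a flexible domain.
\end{proposition}

\begin{proof}
Let $W^+$ be obtained from the subcritical domain $V \cup E$ by gluing the disk cotangent bundle of $L'$ along $\Lambda_+$. Choose a handle decomposition of $L'$ relative to $\Lambda_+$ with a single $n$-handle, the other handles being attached away from the loose chart. Then $W^+$ has a single $n$-handle, and its attaching sphere contains the loose chart. So $W^+$ is flexible.

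The Lagrangian $L = C \cup L'$ is tangent to the Liouville field. Outside $V$ it contains the stable manifolds of all the critical points other than $c_3$. Hence no trajectory runs from $c_3$ to another critical point, and we can raise $c_3$ above all the others. The domain that remains below it is $W(L)$.
\end{proof}

For the opposite conclusion we use the following results of Ganatra, Pardon and Shende. Here $\Fuk(V,\Lambda)$ is the wrapped Fukaya category of $V$ stopped at $\Lambda$.

(a) [GPS2, Theorem 1.1]. If $\Lambda$ is analytic, then $\operatorname{Perf}\Fuk(T^*N,\Lambda)^{\rm op}$ is the category of compact objects among sheaves on $\operatorname{int} N$ with microsupport at infinity in $\Lambda$. Cotangent fibers corepresent stalks, and linking disks of $\Lambda$ corepresent microstalks.

(b) [GPS1, Theorem 1.20]. Removing a stop divides out its linking disks. In particular $\Fuk(V,\Lambda)$ is the quotient of $\Fuk(T^*N,\Lambda)$ by the cotangent fibers over points near $\partial N$.

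(c) [GPS1, Theorem 1.28]. The homotopy pushout of
$$\Fuk(V,\Lambda) \longleftarrow \Fuk(T^*\Lambda) \longrightarrow \Fuk(T^*L)$$
embeds fully faithfully in $\Fuk(W(L))$. The two functors send cotangent fibers of $\Lambda$ to linking disks and to cotangent fibers of $L$, respectively.

Moreover, modules over $\Fuk(T^*\Lambda)$ and $\Fuk(T^*L)$ are derived local systems on $\Lambda$ and $L$, and the second functor induces restriction [Ab],[GPS2]. The analyticity in (a) is harmless: we can make $\Lambda$ analytic by a small contact isotopy and transport sheaves along it [GKS].

\begin{proposition}
\label{prop: nonzero}
Let $L$ be a cap with $\pi_1(L) = \Gamma_1 * \Gamma_2$. Suppose that $\mu$ and $\nu$ generate infinite central subgroups of infinite index in $\Gamma_1$ and $\Gamma_2$, respectively. Then $SH(W(L)) \neq 0$.
\end{proposition}

\begin{proof}
Let $M$ be a vector space of countably infinite dimension over $\F_4$, regarded as a vector space over $\F_2$. Let $T$ be multiplication by a primitive cube root of unity, so that $T - 1$ is invertible. Take the local system on $D \setminus \Sigma$ with stalk $M$ and meridional monodromy $T$. Pull it back to the region $\{-f \le Z < f\} \subset N$ and extend by zero. Call this sheaf $F_0$.

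We claim that the microsupport of $F_0$ at infinity lies in $\Lambda_0$. Over the smooth sheets and the cusp edge this is standard [KS, Section 5.3]. Near $\Sigma$, use the coordinate $X' = (1 + \frac13|X|^2)X$, so that $f = |X'|$. Take the local system on $S^1$ with monodromy $T$, pull it back to the closed set
$$\{(X',y,Z,e) : e \in S^1,\ X' \cdot e \le Z\},$$
and form the derived pushforward along $S^1$. The fiber of this set is empty for $Z < -|X'|$, and is an arc or a point for $-|X'| \le Z < |X'|$. For $Z \ge |X'|$ it is the whole circle, and then its cohomology vanishes because $T-1$ is invertible. So the pushforward is $F_0$. By [KS, Proposition 5.4.4] its microsupport lies in the Legendrian with generating family $X' \cdot e$, which is $\Lambda_0$. This proves the claim.

Now let $F$ be the direct sum of $F_0$ and the constant sheaves with stalk $M$ on $S^{n-1} \times [c+1,c+2)$ and on $S^{n-1} \times [c+1,c+3)$. Its microsupport at infinity lies in $\Lambda$, and it vanishes near $\partial N$. By (a) and (b) it defines a module over $\Fuk(V,\Lambda)$. Up to shifts, its microstalks on $\Lambda_0,\dots,\Lambda_3$ are $M$, $M \oplus M$, $M$ and $M$. Each is concentrated in a single degree, and each is isomorphic to $M$.

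Since the Maslov class of $\Lambda$ is zero, the gradings of $V$ and $T^*L$ can be glued, and we are free to shift the gluing by any integer along each component of $\Lambda$. Choose the shifts so that all four microstalks lie in degree 0. The restriction of our module to $\Fuk(T^*\Lambda)$ is then an ordinary local system with stalk $M$. It is trivial on the spheres $\Lambda_1,\Lambda_2,\Lambda_3$. On $\Lambda_0$ it is given by two automorphisms $T_\mu$ and $T_\nu$ of $M$.

Replace $F$ by the direct sum of countably many copies of itself, and let $M^\infty$ be the new stalk. Induce the $\langle\mu\rangle$-module $(M,T_\mu)$ up to $\Gamma_1$. Since $\langle\mu\rangle$ is central and of infinite index, the restriction of the induced module to $\langle\mu\rangle$ is a countably infinite sum of copies of $(M,T_\mu)$. Thus the action of $\mu$ on $M^\infty$ extends to $\Gamma_1$. In the same way the action of $\nu$ extends to $\Gamma_2$. Together these give a local system on $L$ whose restriction to $\Lambda$ is the one coming from $F$.

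We therefore have a non-zero module over the pushout in (c). Hence $\Fuk(W(L))$ has a non-zero object, and Theorem \ref{thm: SH}(2) applies.
\end{proof}

\begin{remark}
The spheres $\Lambda_1,\Lambda_2,\Lambda_3$ are there to cancel the top homology of $W(L)$, and the price is the isomorphism $M \cong M \oplus M$. Lazarev has observed that exotic Weinstein balls force one to use infinite-dimensional representations of this kind [L].
\end{remark}

\section{Unrecognizability of the standard ball and sphere}

Let $\Gamma$ be a finitely presented group. Embed $\Gamma * \langle \gamma \rangle$, where $\gamma$ has infinite order, in a finitely presented perfect group $\Pi$. This is possible by the Adjan--Rabin construction; see [Mi, Section 3]. For a word $w$ in the generators of $\Gamma$, put $\bar w = [w,\gamma]$. Then $\bar w$ is trivial in $\Pi$ if $w \overset{\Gamma}{=} 1$, and has infinite order otherwise.

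Let
$$K = \langle a_1,a_2,a_3 : a_1^2 = a_2^3 = a_3^7 = a_1a_2a_3 \rangle, \qquad h = a_1a_2a_3 .$$
This group is perfect, $h$ is central and of infinite order, and $K/\langle h \rangle$ is the $(2,3,7)$ triangle group [Mil]. In the triangle group $a_1$ and $a_2$ are rotations of the hyperbolic plane about distinct points, so their commutator is hyperbolic [B, Section 7.39]. Hence $[a_1,a_2]$ and $h$ generate a copy of $\Z^2$ in $K$. Also $K$ is generated by $a_1$ and $a_2$, so adding the relation $[a_1,a_2] = 1$ kills $K$.

Let $\Gamma_w$ be obtained from $\Pi * K$ by adding the relations

(i) $[h,g] = 1$, for each generator $g$ of $\Pi$;

(ii) $\bar w = [a_1,a_2]$.

\begin{lemma}
\label{lem: group}
The group $\Gamma_w$ is perfect.

(1) If $w \overset{\Gamma}{=} 1$ then $h = 1$ in $\Gamma_w$.

(2) If $w \overset{\Gamma}{\neq} 1$ then $h$ generates an infinite central subgroup of infinite index in $\Gamma_w$.
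\end{lemma}

\begin{proof}
The group is a quotient of the perfect group $\Pi * K$. In case (1), relation (ii) kills $K$. In case (2), $\Gamma_w$ is the amalgamated product $(\Pi \times \langle h \rangle) *_{\Z^2} K$. So $K$ embeds in it, and $h$ is central in both factors.
\end{proof}

Let $K'$ be a second copy of $K$, with central element $h'$. Let $g_1,\dots,g_m$ be the generators of $\Gamma_w * K'$; they do not depend on $w$. Let $P_w$ be the presentation with generators $\mu,\nu,g_1,\dots,g_m$, whose relators are those of $\Gamma_w * K'$ together with

(iii) $\nu h'^{-1}$;

(iv) $\mu h^{-1}$.

We realize $P_w$ by a cap. Start with $\natural_2(S^1 \times D^{n-1})$, whose boundary is $\Lambda_0$. Take its connected sum with $m$ copies of $S^1 \times S^{n-1}$, and remove three open balls. Identify the new boundary spheres with $\Lambda_1,\Lambda_2,\Lambda_3$ in such a way that, with their boundary orientations, they project to $S^{n-1}$ with degrees $1,1,-1$. The result is a cap $L^0$, and $\pi_1(L^0)$ is free on $\mu,\nu,g_1,\dots,g_m$.

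Since $\mu \neq 0$ in $H_1(\Lambda;\Z_2)$, there is a spin structure on $\Lambda$ that extends over the cobordism $C$ of Lemma \ref{lem: surgery}. It extends over $L^0$, and is induced by a stable parallelization of $L^0$. A loop in the interior of $L^0$ has two normal framings up to homotopy. For exactly one of them, the {\it spin framing}, the spin structure extends over the trace of the surgery, and then so does the stable parallelization. Let $L_w$ be obtained from $L^0$ by surgery, with the spin framings, on disjoint loops representing the relators of $P_w$. Then $L_w$ is a parallelizable cap, and
$$\pi_1(L_w) = \Gamma_w * K', \qquad \mu = h, \quad \nu = h'.$$
In particular $H_1(L_w) = 0$. Write $W_w = W(L_w)$.

The next proposition is where Gordon's argument enters. It is essential when $n = 4$, because a null-homotopic loop in the boundary of a 4-manifold need not bound an embedded disk.

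\begin{proposition}
\label{prop: AC}
If $w \overset{\Gamma}{=} 1$ then $L_w$ is diffeomorphic, relative to its boundary, to a cap $C \cup_{\Lambda_+} L'$ with $L'$ connected.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: group}(1), $h$ is a consequence of the relators other than (iv). So relator (iv) can be replaced by $\mu$ using Andrews--Curtis moves, as in [G, Lemma 2.5].

We can carry out all these moves at once. Let $L''$ be the result of the surgeries on the other loops. In $L''$ the last loop is homotopic to a copy $\mu'$ of $\mu$ pushed into the interior. Since $n \ge 4$ it is isotopic to $\mu'$, and the isotopy respects the spin framings. So $L_w$ is obtained from $L''$ by surgery on $\mu'$ with the spin framing.

The framing of the 2-handle of $C$, together with the collar direction, is a framing of $\mu'$. It is the spin framing, by our choice of spin structure on $\Lambda$. After surgery with this framing, the annulus from $\mu$ to $\mu'$ closes up to a properly embedded disk, and a neighborhood of the union of this disk and $\Lambda$ is $C$. The complement is connected because the disk has codimension at least 2.
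\end{proof}

\begin{lemma}
\label{lem: ball}
For every $w$ there is a subcritical Weinstein cobordism $E_w$ such that $W_w \cup E_w$ is diffeomorphic to $B^{2n}$.
\end{lemma}

\begin{proof}
We have $H_k(W_w,V) \cong H_k(L_w,\Lambda) \cong H^{n-k}(L_w)$. The boundary map $H_n(L_w,\Lambda) \to H_{n-1}(V)$ is multiplication by $1+1-1$, because $\Lambda_0$ is null-homotopic in $V$. Hence
$$H_n(W_w) = 0, \qquad H_{n-1}(W_w) \cong H^1(L_w) = 0, \qquad H_{n-2}(W_w) \cong H^2(L_w).$$
The last group is free, since $H_1(L_w) = 0$.

Next we show that $TW_w$ is trivial as a complex bundle. Parallelizations of $N$ and $L_w$ trivialize it over $V$ and over $L_w$. The two trivializations are homotopic over the 1-skeleton of $\Lambda$, because the Maslov class is zero. Now $\Lambda$ has a cell structure with cells only in dimensions $0$, $1$, $n-2$ and $n-1$. So $TW_w$ is trivial over the $(n-2)$-skeleton of $V \cup (\Lambda \times I) \cup L_w$. The remaining obstructions lie in $H^{n-1}$ and $H^n$ of $W_w$, and these vanish with any constant coefficients.

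Now attach handles of index at most $n-2$ to make $W_w$ $(n-3)$-connected. The group $H_{n-2}$ remains free, and we kill a basis for it with $(n-1)$-handles. The attaching spheres can be embedded in the boundary by general position. For $k \le n-2$ the map $\pi_k SO(2n-1-k) \to \pi_k SO(2n)$ is onto, so they can be framed in such a way that the trivialization of the tangent bundle extends. The almost complex structure then extends too, and Theorem \ref{thm: CE}(1) makes these handles into a subcritical Weinstein cobordism $E_w$. The union $W_w \cup E_w$ is contractible and has simply connected boundary, so it is a ball by the h-cobordism theorem.
\end{proof}

\begin{proposition}
\label{prop: dichotomy}
Let $E_w$ be any subcritical Weinstein cobordism such that $B_w = W_w \cup E_w$ is diffeomorphic to $B^{2n}$.

(1) If $w \overset{\Gamma}{=} 1$ then $B_w$ is homotopic to the standard ball.

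(2) If $w \overset{\Gamma}{\neq} 1$ then $SH(B_w) \neq 0$.
\end{proposition}

\begin{proof}
(1) By Propositions \ref{prop: AC} and \ref{prop: flexible}, there is a Weinstein 3-handle $H^3$ such that $W_w \cup H^3$ is homotopic to a flexible domain. By general position its attaching sphere misses the stable manifolds of $E_w$, which meet $\partial W_w$ in dimension at most $n-2$. So we may attach $H^3$ after $E_w$. Then $B_w \cup H^3 = (W_w \cup H^3) \cup E_w$ is also homotopic to a flexible domain.

As a smooth handle, $H^3$ is attached to $\partial B_w \cong S^{2n-1}$ along an unknotted 2-sphere, and its framing is unique because $\pi_2 SO(2n-3) = 0$. So it is cancelled by a smooth 4-handle $H^4$. The almost complex structure extends over $H^4$, since $\pi_3(SO(2n)/U(n)) = 0$. As $4 \le n$, Theorem \ref{thm: CE}(1) makes $H^4$ a flexible Weinstein handle.

The cobordism $H^3 \cup H^4$ is flexible and is diffeomorphic to a product. By Theorem \ref{thm: CE}(2), $B_w$ is homotopic to $B_w \cup H^3 \cup H^4$. The latter is homotopic to a flexible domain and is diffeomorphic to a ball, so it is standard by the same theorem.

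(2) By Lemma \ref{lem: group}(2), $L_w$ satisfies the hypothesis of Proposition \ref{prop: nonzero}, with $\Gamma_1 = \Gamma_w$ and $\Gamma_2 = K'$. So $SH(W_w) \neq 0$, and hence $SH(B_w) \neq 0$ by Theorem \ref{thm: SH}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Lemma \ref{lem: ball} and Proposition \ref{prop: dichotomy}, it only remains to compute a polynomial form that is homotopic to some $B_w$.

We use semialgebraic manifolds, maps and forms, of class $C^r$ for a fixed large $r$ and defined over the real algebraic numbers. These objects can be listed, and first order statements about them are decidable by Tarski's algorithm. They admit partitions of unity, and on compact manifolds they approximate smooth objects; see [BCR]. The Liouville condition is $C^1$-open, so a semialgebraic Liouville domain determines a smooth one up to homotopy.

Up to homotopy, $W(L)$ is the union of two pieces. The first consists of $V$ and the disk cotangent bundle of a collar of $\partial L$, and does not depend on $L$. The second is the disk cotangent bundle of the rest of $L$, with its canonical form. Fix once and for all a semialgebraic approximation to the first piece that has the canonical form where the two overlap. Also fix a semialgebraic model of $L^0$ and of its stable parallelization. The relators of $P_w$ give explicit loops in $L^0$, and the parallelization determines their framings. So we can compute a semialgebraic model of $L_w$, and hence one of $W_w$.

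Now list all semialgebraic tuples consisting of

\begin{itemize}
\item a 1-form $\lambda$ on $B^{2n}$ and an embedding $\iota : W_w \to \operatorname{int} B^{2n}$;
\item a function $\varphi$ on $B^{2n} \setminus \operatorname{int}\iota(W_w)$, and finitely many charts in the interior of this cobordism.
\end{itemize}

For each tuple we can decide whether the following conditions hold. The form $\lambda$ is Liouville, and $\iota^*\lambda$ is the given form on $W_w$. In each chart $(\lambda,\varphi)$ is the standard polynomial model of a Weinstein critical point of index less than $n$. The function $\varphi$ is constant on each boundary component, and away from the centers of the charts its derivative along the Liouville field is positive.

Some tuple satisfies these conditions. To see this, take the ball given by Lemma \ref{lem: ball}, with its critical points in standard form, and identify it with $B^{2n}$. Approximate the embedding of $W_w$ and the charts by semialgebraic ones. Use these to define $\lambda$ near $W_w$, and $\lambda$ and $\varphi$ near the critical points. Elsewhere, interpolate to semialgebraic approximations of the original $\lambda$ and $\varphi$, keeping $\varphi$ constant on the boundary components. The remaining conditions are open.

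Take the first tuple that satisfies the conditions. Smoothing it away from the centers of the charts shows that $(B^{2n},\lambda)$ is homotopic to a domain $B_w$ as in Proposition \ref{prop: dichotomy}. Finally, search for a polynomial form $\lambda_w$ such that every convex combination of $\lambda$ and $\lambda_w$ is a Liouville form. This condition is decidable, and it holds for all sufficiently close approximations to $\lambda$.
\end{proof}

From now on let $\Gamma$ be a finitely presented group with unsolvable word problem, for example the one in [KLR].

\begin{proof}[Proof of Theorem \ref{thm: sphere}]
The form $\lambda_w$ restricts to a polynomial contact form on $S^{2n-1}$. The contact structure is Weinstein fillable, and hence Stein fillable [CE]. If $w \overset{\Gamma}{=} 1$ it is standard, by Theorem \ref{thm: main}(1) and Gray stability. If $w \overset{\Gamma}{\neq} 1$ it is not standard, by Theorems \ref{thm: main}(2) and \ref{thm: SH}(3). An algorithm recognizing the standard structure would therefore solve the word problem in $\Gamma$.
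\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ball}]
If $w \overset{\Gamma}{=} 1$ then $\lambda_w$ has all four properties, since homotopic Liouville domains have symplectomorphic completions [CE, Proposition 11.8].

Suppose $w \overset{\Gamma}{\neq} 1$. Then (4) fails. A symplectic embedding of $(B^{2n},d\lambda_w)$ in $\R^{2n}$ would be exact and would lie in a large round ball. So (2) fails by Theorem \ref{thm: SH}(1), and hence so does (1). By Theorem \ref{thm: CE}(2), (3) fails as well.
\end{proof}

We end by noting that the ball can be replaced by other domains, including all subcritical ones. Here the input is a semialgebraic Liouville domain.

\begin{theorem}
\label{thm: general}
Let $X_0$ be a connected Liouville domain of dimension $2n \ge 8$ with $SH(X_0) = 0$. No algorithm decides whether a Liouville domain diffeomorphic to $X_0$ is homotopic to $X_0$, or whether its completion is exact symplectomorphic to that of $X_0$.
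\end{theorem}

\begin{proof}
Let $X_w$ be obtained by joining $X_0$ and $(B^{2n},\lambda_w)$ by a Weinstein 1-handle. It is diffeomorphic to $X_0$, and a model of it can be found by a search as in the proof of Theorem \ref{thm: main}.

If $w \overset{\Gamma}{=} 1$ then the ball is standard and cancels the 1-handle, so $X_w$ is homotopic to $X_0$. If $w \overset{\Gamma}{\neq} 1$ then, by Theorem \ref{thm: SH}(1), $(B^{2n},\lambda_w)$ has no exact embedding in the completion of $X_0$. Since it is a subdomain of $X_w$, neither equivalence holds.
\end{proof}

\medskip

{\bf Tool Use.} This paper was written by an AI system. The proofs do not rely on machine computation.

\end{document}
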